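# Weak square from the failure of SCH at $\aleph_\omega$, and the tree property at all successors of singular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if $\aleph_\omega$ is a strong limit cardinal and $2^{\aleph_\omega}>\aleph_{\omega+1}$, then there is a special $\aleph_{\omega+1}$-Aronszajn tree. This answers a question of Woodin from the early 1980s. It follows that $\aleph_{\omega+1}$ and $\aleph_{\omega+2}$ cannot both have the tree property when $\aleph_\omega$ is a strong limit. In the other direction, we construct from a proper class of supercompact cardinals a model of GCH in which the successor of every singular cardinal has the strong tree property and the strong system property. This answers questions of Lambie-Hanson and of Jakob and Poveda.

## 1. Introduction

### Woodin's question

We say that the Singular Cardinal Hypothesis (SCH) *fails at* $\mu$ if $\mu$ is a singular strong limit cardinal and $2^\mu>\mu^+$. Magidor [12] showed that SCH can fail at $\aleph_\omega$. Magidor and Shelah [14] showed that $\aleph_{\omega+1}$ can have the tree property. In the early 1980s Woodin asked whether the failure of SCH at $\aleph_\omega$ implies that there is an $\aleph_{\omega+1}$-Aronszajn tree; see [15, §1] and [5, §2].

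At larger cardinals the corresponding implication is consistently false.

- Gitik and Sharon [6] obtained the failure of both SCH and weak square at $\aleph_{\omega^2}$.
- Neeman [15] obtained the failure of SCH at a large $\mu$ together with the tree property at $\mu^+$. Sinapova [17] did the same for $\mu=\aleph_{\omega^2}$.
- Sinapova and Unger [18] obtained the tree property at both $\aleph_{\omega^2+1}$ and $\aleph_{\omega^2+2}$, with $\aleph_{\omega^2}$ a strong limit.

Whether these results can be brought down to $\aleph_\omega$ has remained open. We show that none of them can.

Recall that *weak square*, $\square^*_\mu$, asserts that there is a sequence $\langle\mathcal C_\alpha:\alpha<\mu^+\text{ limit}\rangle$ such that:

- each $\mathcal C_\alpha$ is a nonempty family of at most $\mu$ clubs in $\alpha$, each of order type at most $\mu$;
- if $C\in\mathcal C_\alpha$ and $\beta<\alpha$ is a limit point of $C$, then $C\cap\beta\in\mathcal C_\beta$.

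By Jensen [10], $\square^*_\mu$ is equivalent to the existence of a special $\mu^+$-Aronszajn tree.

**Theorem A (ZFC).** *Let $\mu=\aleph_{\delta+\omega}$ for some ordinal $\delta$; for example, $\mu=\aleph_\omega$. If $\mu$ is a strong limit and $2^\mu>\mu^+$, then $\square^*_\mu$ holds.*

If instead $2^\mu=\mu^+$, then there is a special $\mu^{++}$-Aronszajn tree by Specker's theorem [19]. This gives the following.

**Corollary.** *If $\mu=\aleph_{\delta+\omega}$ is a strong limit, then there is a special Aronszajn tree on $\mu^+$ or on $\mu^{++}$.*

Every singular cardinal below $\aleph_{\omega^2}$ has the form $\aleph_{\delta+\omega}$. So $\aleph_{\omega^2}$ is the least possible cardinal in each of [6], [17] and [18]. Also, if every regular cardinal above $\aleph_1$ has the tree property, then no $\aleph_{\delta+\omega}$ is a strong limit. Finally, since weak square implies the approachability property, SCH and approachability cannot both fail at $\aleph_\omega$.

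### The tree property under GCH

Lambie-Hanson [11] introduced the *strong system property*. At $\mu^+$, for singular $\mu$, it implies that the tree property holds after every forcing of size less than $\mu$. He proved it consistent at $\aleph_{\omega^2+1}$ and asked whether it can hold at $\aleph_{\omega+1}$. Hayut and Magidor [8] made the tree property at $\aleph_{\omega+1}$ indestructible under small $\sigma$-closed forcing.

Golshani and Hayut [7] obtained the tree property on any countable initial segment of the successors of singular cardinals. Adkisson [2] strengthened this to the super tree property, and obtained the strong tree property on longer bounded segments. Jakob and Poveda [9] built a model with no *special* Aronszajn tree at any successor of a singular cardinal. They asked whether the tree property can hold at all such cardinals [9, Question 5.4].

Our second theorem answers both questions.

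**Theorem B.** *If ZFC with a proper class of supercompact cardinals is consistent, then so is ZFC + GCH + "for every singular $\mu$, the cardinal $\mu^+$ has the strong system property and the strong tree property". For $\mu=\aleph_\omega$ alone, infinitely many supercompact cardinals suffice to obtain both properties.*

Sections 2 and 3 prove Theorem A. Section 4, which is independent of them, proves Theorem B.

## 2. An ultrapower with an extra predicate

Throughout Sections 2 and 3, assume the hypotheses of Theorem A. Put
$$\lambda=\mu^+,\qquad \sigma_n=\aleph_{\delta+n+1}\quad(n<\omega).$$

Here is the plan. We add a predicate to an ultrapower of the universe. In the expanded structure, a definable unbounded subset of the image of $\lambda$ injects into an ordinal below the image of $\mu$. The structure is ill-founded, but definable sets of ordinals in it have least elements, so we can minimize that ordinal. Weak square is then read off from a minimal injection.

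### 2.1. Cardinal arithmetic

We use one result of pcf theory, due to Shelah [16]; see [1, §5]:
$$\max\operatorname{pcf}\{\sigma_n^+:n<\omega\}=\operatorname{cf}([\mu]^{\sigma_0},\subseteq).$$
Since $\mu$ is a strong limit of countable cofinality,
$$2^\mu=\mu^{\sigma_0}=2^{\sigma_0}\cdot\operatorname{cf}([\mu]^{\sigma_0},\subseteq).$$
Hence the maximum above is $2^\mu$. Fix an ultrafilter $U$ on $\omega$, necessarily nonprincipal, such that
$$\operatorname{cf}\Big(\prod_{n<\omega}\sigma_n^+\big/U\Big)>\lambda. \tag{1}$$

For each infinite $\tau<\mu$ we have $\sigma_0^\tau<\mu$, and Hausdorff's formula gives $\sigma_n^\tau=\sigma_n\cdot\sigma_0^\tau$. Therefore
$$\sigma^\tau=\sigma\quad\text{for every cardinal }\sigma\text{ with }\sigma_0^\tau\le\sigma<\mu. \tag{2}$$

### 2.2. A matrix closed under coding

Call a set $x$ *$n$-short* if $\sigma_n^{|x|}\le\sigma_n$. An $n$-short set has size less than $\sigma_n$. A set of size $\sigma_n$ has at most $\sigma_n$ many $n$-short subsets.

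**Lemma 1.** *There are sets $D_{\xi,n}\subseteq\lambda$ for $\xi<\lambda$ and $n<\omega$, a family $\mathcal X\subseteq[\lambda]^{<\mu}$, and an injection $c:\mathcal X\to\lambda$ with the following properties.*

*(a) $|D_{\xi,n}|\le\sigma_n$.*

*(b) If $\eta<\xi$, then $D_{\eta,n}\subseteq D_{\xi,n}$ for all sufficiently large $n$.*

*(c) For each $\alpha<\lambda$ there is $\xi$ such that $\alpha\in D_{\xi,n}$ for all sufficiently large $n$.*

*(d) If $x\subseteq\lambda$ is $n$-short, then $x\subseteq D_{\xi,n}$ if and only if $x\in\mathcal X$ and $c(x)\in D_{\xi,n}$.*

*Proof.* Let $\Omega=2^\mu$ and fix an injection $c:[\Omega]^{<\mu}\to\Omega$. Call $D\subseteq\Omega$ *$n$-closed* if
$$x\subseteq D\iff c(x)\in D$$
for every $n$-short $x\subseteq\Omega$. Every subset of $\Omega$ of size at most $\sigma_n$ is contained in an $n$-closed set of size at most $\sigma_n$. To see this, close under both implications in $\sigma_n$ steps and use the regularity of $\sigma_n$.

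Write each $\xi<\lambda$ as an increasing union $\bigcup_n I_{\xi,n}$ with $|I_{\xi,n}|\le\sigma_n$. Recursively choose an $n$-closed set $D_{\xi,n}$ of size at most $\sigma_n$ that contains
$$\{\xi\}\ \cup\ \bigcup_{m<n}D_{\xi,m}\ \cup\ \bigcup_{\eta\in I_{\xi,n}}D_{\eta,n}.$$
The union $M$ of all the $D_{\xi,n}$ has size $\lambda$. Restrict $c$ to $\mathcal X=\{x\in[M]^{<\mu}:c(x)\in M\}$. Then (a)–(d) hold with $M$ as the underlying set. Transfer everything to $\lambda$ by a bijection. ∎

### 2.3. The structure $(\mathcal N,H)$

Let $\mathcal N$ be the ultrapower $(V_{\lambda^+},\in)^\omega/U$. We write $[x_n]$ for the class of $\langle x_n:n<\omega\rangle$, and $x^*$ for the class of the constant sequence with value $x$.

We identify an element of $\mathcal N$ with the set of its members in the sense of $\mathcal N$. Sets, relations and functions that arise in this way are called *internal*. For internal $y$, the notation $|y|$ means cardinality as computed in $\mathcal N$. In contrast, "number of elements" always refers to true cardinality in $V$.

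Countable subsets of an ordinal of uncountable cofinality are bounded. Hence
$$\text{if }\gamma\le\lambda\text{ and }\operatorname{cf}(\gamma)>\omega,\text{ then }\{\beta^*:\beta<\gamma\}\text{ is cofinal in }\gamma^*. \tag{3}$$

Call an internal set $X$ *small* if $|X|\le\tau^*$ for some cardinal $\tau<\mu$. We use two facts repeatedly.

- A small set has fewer than $\mu$ elements, because $\tau^{\aleph_0}<\mu$.
- Any $\tau<\mu$ elements $[a^i_n]$ of $\mathcal N$, where $i<\tau$, belong to a single small set, namely $[\{a^i_n:i<\tau\}]$.

Let $d_\xi=[D_{\xi,n}]$. By Lemma 1(b), the sequence $\langle d_\xi:\xi<\lambda\rangle$ is $\subseteq$-increasing. Define
$$H=\bigcup_{\xi<\lambda}d_\xi\subseteq\lambda^*.$$

**Lemma 2.**

*(a) $\alpha^*\in H$ for every $\alpha<\lambda$.*

*(b) If $X$ is small, then $H\cap X$ is internal.*

*(c) If $y\subseteq\lambda^*$ is small, then $y\subseteq H$ if and only if $y\in\mathcal X^*$ and $c^*(y)\in H$.*

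*Proof.* Part (a) follows from Lemma 1(c).

For (b), the set $H\cap X$ has fewer than $\lambda$ elements. Since $\lambda$ is regular, $H\cap X=d_\xi\cap X$ for some $\xi$.

For (c), write $y=[y_n]$ with $y_n\subseteq\lambda$ and $|y_n|\le\tau<\mu$ for all $n$. By (2), $y_n$ is $n$-short for all large $n$. By Lemma 1(d) and Łoś's theorem, for every $\xi$,
$$y\subseteq d_\xi\iff y\in\mathcal X^*\text{ and }c^*(y)\in d_\xi.$$
As in (b), $y\subseteq H$ if and only if $y\subseteq d_\xi$ for some $\xi$. ∎

From now on, *definable* means first-order definable with parameters in the expanded structure $(\mathcal N,H)$.

**Lemma 3 (separation for small sets).** *If $B\subseteq\mathcal N^k$ is definable and $X$ is small, then $B\cap X^k$ is internal.*

*Proof.* We argue by induction on the defining formula, for all small $X$ simultaneously. Atomic formulas are handled by Łoś's theorem and Lemma 2(b). Boolean combinations are immediate.

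Suppose $B=\{\bar a:\exists b\ (\bar a,b)\in B'\}$ and the lemma holds for $B'$. Choose a witness $b$ for each $\bar a\in B\cap X^k$. Fewer than $\mu$ witnesses are chosen, so some small $X'\supseteq X$ contains them all. Then
$$B\cap X^k=\{\bar a\in X^k:\exists b\ (\bar a,b)\in B'\cap (X')^{k+1}\}.$$
The relation $B'\cap(X')^{k+1}$ is internal by induction, so $B\cap X^k$ is internal. ∎

**Lemma 4 (least elements).** *Every nonempty definable set $B$ of ordinals of $\mathcal N$ has a least element.*

*Proof.* We first recall a standard fact from pcf theory: the ordinals of $\mathcal N$ contain no strictly decreasing sequence $\langle[\alpha^i_n]:i<(2^{\aleph_0})^+\rangle$. Otherwise, colour each pair $i<j$ by some $n$ with $\alpha^j_n<\alpha^i_n$. The Erdős–Rado theorem gives an infinite homogeneous set, and hence an infinite decreasing sequence of true ordinals.

It follows that $B$ has a coinitial subset with at most $2^{\aleph_0}<\mu$ elements. Let $X$ be a small set containing this subset. By Lemma 3, $B\cap X$ is a nonempty internal set of ordinals, so it has a least element. Since $B\cap X$ is coinitial in $B$, that element is least in $B$. ∎

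## 3. Proof of Theorem A

For an internal relation $R\subseteq\lambda^*\times\lambda^*$, put
$$A_R=\{a\in H:\forall b\in H\ (a,b)\in R\}.$$
Call an ordinal $\theta$ of $\mathcal N$ *attainable* if there are an internal relation $R\subseteq\lambda^*\times\lambda^*$ and an internal function $s:\lambda^*\to\mu^*$ such that

- $A_R$ is unbounded in $\lambda^*$, and
- $s$ maps $A_R$ injectively into $\theta$.

Both $R$ and $s$ range over elements of $\mathcal N$. So the set of attainable ordinals is definable.

The next lemma is the only place where (1) is used. Its recursion is modelled on Shelah's construction of good scales from a failure of SCH [16].

**Lemma 5.** *The ordinal $[\sigma_n^+]$, which is less than $\mu^*$, is attainable.*

*Proof.* We define $f_\alpha\in\prod_n\sigma_n^+$ by recursion on $\alpha<\lambda$. For $\xi<\lambda$ let
$$g_{\alpha,\xi}(n)=\sup\{f_\beta(n):\beta\in D_{\xi,n}\cap\alpha\}.$$
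By Lemma 1(a), $g_{\alpha,\xi}(n)<\sigma_n^+$. By (1), we can choose $f_\alpha$ so that $g_{\alpha,\xi}<_U f_\alpha$ for *all* $\xi<\lambda$.

Put $s_n(\alpha)=f_\alpha(n)$ and $s=[s_n]$. Then $s$ maps $\lambda^*$ into $[\sigma_n^+]$. Let
$$R=\{(a,b)\in\lambda^*\times\lambda^*: b<a\rightarrow s(b)<s(a)\}.$$
Since $A_R\subseteq H$, the function $s$ is strictly increasing on $A_R$.

By (3), it remains to show that $\alpha^*\in A_R$ for every $\alpha<\lambda$. We know that $\alpha^*\in H$. Let $b=[b_n]\in H$ with $b<\alpha^*$, say $b\in d_\xi$. For $U$-almost all $n$ we have $b_n\in D_{\xi,n}\cap\alpha$ and
$$s_n(b_n)=f_{b_n}(n)\le g_{\alpha,\xi}(n)<f_\alpha(n)=s_n(\alpha).$$
Thus $s(b)<s(\alpha^*)$, as required. ∎

By Lemmas 4 and 5, there is a **least** attainable ordinal $\theta$, and $\theta<\mu^*$. Fix witnesses $R$ and $s$ for $\theta$, and write $A=A_R$.

The set $A$ is unbounded in $\lambda^*$, so by (3) it has at least $\lambda$ elements. It therefore cannot inject into a small set. Hence
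$$\tau^*<\theta\quad\text{for every }\tau<\mu. \tag{4}$$

We now apply the minimality of $\theta$ to codes of small subsets of $A$.

**Lemma 6.** *For every $\zeta<\theta$ there is $\eta<\lambda$ with the following property. If $y\subseteq A$ is small and $s[y]\subseteq\zeta$, then $y\in\mathcal X^*$ and $c^*(y)<\eta^*$.*

*Proof.* By Lemma 2(c), every such $y$ belongs to $\mathcal X^*$. Fix an infinite cardinal $\tau<\mu$ and let
$$A'=\{c^*(y): y\subseteq A\text{ is internal},\ |y|\le\tau^*,\ s[y]\subseteq\zeta\}.$$
It suffices to show that $A'$ is bounded in $\lambda^*$. Indeed, (3) then gives a bound $\eta_n^*$ for each $\tau=\sigma_n$, and we take $\eta=\sup_n\eta_n$.

*The set $A'$ has the form $A_{R'}$.* Define the internal sets
$$P=\{y\in\mathcal X^*:|y|\le\tau^*,\ s[y]\subseteq\zeta\},$$
$$R'=\{(c^*(y),b): y\in P,\ b\in\lambda^*,\ y\times\{b\}\subseteq R\}.$$
Since $H$ is nonempty and $c^*$ is injective,
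$$A_{R'}=\{c^*(y):y\in P,\ c^*(y)\in H,\ y\times H\subseteq R\}.$$
For $y\in P$, Lemma 2(c) says that $c^*(y)\in H$ is equivalent to $y\subseteq H$. The conditions $y\subseteq H$ and $y\times H\subseteq R$ together say exactly that $y\subseteq A$. So $A_{R'}=A'$.

*An internal function maps $A'$ injectively into an ordinal below $\theta$.* In $\mathcal N$, let
$$\sigma=\max\{|\zeta|,(\sigma_0^\tau)^*\}.$$
By (4), $\sigma<\theta<\mu^*$. By (2) and Łoś's theorem, $\mathcal N$ satisfies $\sigma^{\tau^*}=\sigma$. So there is an internal injection $e:[\zeta]^{\le\tau^*}\to\sigma$. Define an internal function $s':\lambda^*\to\sigma$ by
$$s'(c^*(y))=e(s[y])\quad\text{for }y\in P,$$
and let $s'$ be $0$ elsewhere. Since $s$ is injective on $A$, distinct subsets of $A$ have distinct images under $s$. Hence $s'$ is injective on $A'$.

If $A'$ were unbounded, then $R'$ and $s'$ would show that $\sigma$ is attainable. This would contradict the minimality of $\theta$. ∎

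**Lemma 7.** *There are a definable unbounded set $E\subseteq\lambda^*$ and families $\mathcal P_\beta\subseteq[\lambda]^{<\mu}$, for $\beta<\lambda$, such that $|\mathcal P_\beta|\le\mu$ and every small $y\subseteq E\cap\beta^*$ belongs to $(\mathcal P_\beta)^*$.*

*Proof.* Let
$$E=\{a\in A:\forall b\in A\ (a<b\rightarrow s(a)<s(b))\}.$$
Fix $\beta<\lambda$. By Lemma 4, the set $\{s(a):a\in A,\ a\ge\beta^*\}$ has a least element $\zeta<\theta$. Say $\zeta=s(a)$, where $a\in A$ and $a\ge\beta^*$. Since $s$ is injective on $A$, we have $a\in E$. Thus $E$ is unbounded.

If $a'\in E\cap\beta^*$, then $a'<a$, and so $s(a')<\zeta$. Take $\eta$ from Lemma 6 for this $\zeta$, and put $\mathcal P_\beta=\{x\in\mathcal X:c(x)<\eta\}$. This family has size at most $\mu$ because $c$ is injective. ∎

We now leave the ultrapower. For a set of ordinals $Y$, let $\operatorname{acc}(Y)$ be the set of its limit points below $\sup Y$.

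For each $\beta<\lambda$, choose $a_\beta\in E$ and $h(\beta)<\lambda$ with $\beta^*\le a_\beta<h(\beta)^*$. Let $K\subseteq\lambda$ be the club of limit ordinals closed under $h$.

**Lemma 8.** *There is a sequence $\langle C_\gamma:\gamma\in\operatorname{acc}(K)\rangle$ such that each $C_\gamma\subseteq K$ is a club in $\gamma$ of order type $\operatorname{cf}(\gamma)$, and for every $\beta<\lambda$,*
$$|\{C_\gamma\cap\beta:\gamma\in\operatorname{acc}(K),\ \gamma>\beta\}|\le\mu.$$

*Proof.* If $\operatorname{cf}(\gamma)=\omega$, let $C_\gamma\subseteq K$ be cofinal in $\gamma$ with order type $\omega$. Its proper initial segments are finite, so such $\gamma$ contribute at most $\mu$ sets for each $\beta$.

Suppose $\operatorname{cf}(\gamma)>\omega$. Since $\mu$ is singular, $\operatorname{cf}(\gamma)<\mu$. So there is a small set $X$ that contains $a_\beta$ for cofinally many $\beta<\gamma$. By Lemma 3, the set
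$$Y=X\cap E\cap\gamma^*$$
is internal, and it is clearly small. It is unbounded in $\gamma^*$, by (3) and because $\gamma\in K$. We may therefore write $Y=[Y_n]$, where each $Y_n$ is an unbounded subset of $\gamma$. Since $\operatorname{cf}(\gamma)>\omega$, we can choose a club
$$C_\gamma\subseteq K\cap\bigcap_{n<\omega}\operatorname{acc}(Y_n)$$
in $\gamma$ of order type $\operatorname{cf}(\gamma)$.

Let $\beta<\gamma$. By Lemma 7, $[Y_n\cap\beta]=Y\cap\beta^*$ belongs to $(\mathcal P_\beta)^*$. So $Y_n\cap\beta\in\mathcal P_\beta$ for some $n$. The set $C_\gamma\cap\beta$ is contained in the closure of $Y_n\cap\beta$.

Thus $C_\gamma\cap\beta$ is a subset of the closure of a member of $\mathcal P_\beta$. There are at most $\mu$ such closures. Each has size less than $\mu$, and hence has fewer than $\mu$ subsets. This gives the bound. ∎

*Proof of Theorem A.* Let $\pi:\lambda\to K$ be the increasing enumeration of $K$. For limit $\varepsilon<\lambda$, put $C'_\varepsilon=\pi^{-1}[C_{\pi(\varepsilon)}]$. This is a club in $\varepsilon$ of order type less than $\mu$. For limit $\alpha<\lambda$, let
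$$\mathcal C_\alpha=\{C'_\varepsilon\cap\alpha:\ \alpha\le\varepsilon<\lambda,\ \varepsilon\text{ limit},\ \sup(C'_\varepsilon\cap\alpha)=\alpha\}.$$
This family contains $C'_\alpha$ and consists of clubs in $\alpha$ of order type less than $\mu$. It has size at most $\mu$, by Lemma 8 applied to $\beta=\pi(\alpha)$. The coherence requirement holds by definition. So $\langle\mathcal C_\alpha\rangle$ is a $\square^*_\mu$-sequence. ∎

**Remark.** The form of $\mu$ is essential in Lemma 6. There (2) is applied to a cardinal $\sigma$ over which we have no control. For $\mu=\aleph_{\omega^2}$, the least attainable ordinal could be, in $\mathcal N$, the successor of a singular cardinal $\sigma$ of countable cofinality. Then $\sigma^{\aleph_0}\ge\theta$, and minimality gives nothing. This is why the argument does not apply in the Gitik–Sharon model.

## 4. Proof of Theorem B

In this section $\mu$ is a singular strong limit cardinal of any cofinality. A poset $D$ is *$\mu^+$-directed* if every subset of size at most $\mu$ has a strict upper bound. A forcing is *$\rho$-closed* if decreasing sequences of length less than $\rho$ have lower bounds.

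### 4.1. Systems

Let $D$ be $\mu^+$-directed. A *strong $(D,\mu)$-system* consists of levels $S_x=\{x\}\times\mu_x$ for $x\in D$, where $0<\mu_x\le\mu$, and a set $\mathcal R$ of fewer than $\mu$ binary relations $<_R$ on $\bigcup_xS_x$. For all $x<y$ in $D$ we require:

**(S1)** If $u\in S_x$, $v\in S_y$, and $u<_Rw$ and $v<_Rw$ for some $w$, then $u<_Rv$.

**(S2)** For every $v\in S_y$ there are $u\in S_x$ and $R\in\mathcal R$ with $u<_Rv$.

A *cofinal branch* consists of a relation $R\in\mathcal R$, a cofinal set $B\subseteq D$, and nodes $u_x\in S_x$ for $x\in B$, such that $u_x<_Ru_y$ whenever $x<y$ are in $B$.

Suppose every strong $(D,\mu)$-system has a cofinal branch. Then $\mu^+$ has both properties in Theorem B.

- The *strong system property* of [11] says that every strong $\mu^+$-system with fewer than $\mu$ relations has a cofinal branch. Such a system is a strong $(D,\mu)$-system in which $D$ is an unbounded subset of $\mu^+$.
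- The *strong tree property* concerns lists $\langle t_x\subseteq x:x\in\mathcal P_{\mu^+}(\Lambda)\rangle$, for $\Lambda\ge\mu^+$, whose levels $L_x=\{t_y\cap x:y\supseteq x\}$ have size at most $\mu$. It asks for $b\subseteq\Lambda$ with $b\cap x\in L_x$ for all $x$. The levels form a strong $(\mathcal P_{\mu^+}(\Lambda),\mu)$-system under the single relation of restriction. The union of a cofinal branch is such a set $b$.

For regular uncountable $\rho$, consider the following generic form of strong compactness.

> $(*)_\rho$: For every $\rho^+$-complete proper filter $F$ on a set $Z$, some $\rho$-closed forcing adds a $\rho$-complete ultrafilter on the ground-model algebra $\mathcal P(Z)$ that extends $F$.

**Proposition 9.** *If $(*)_\rho$ holds for unboundedly many regular $\rho<\mu$, then every strong $(D,\mu)$-system has a cofinal branch.*

We follow the two-step scheme of Magidor and Shelah [14]: first narrow the system, then find a branch. The new ingredient is the next lemma, which brings the result of each step back to the ground model.

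Given a name $\dot f$ for a function on $D$, a value $i$ and a condition $q$, let
$$B_i(q)=\{x\in D:\text{some extension of }q\text{ forces }\dot f(x)=i\}.$$

**Lemma 10.** *Let $D$ be $\mu^+$-directed, let $|I|<\rho<\mu$, and let $\mathbb P$ be $\rho$-closed. Let $\dot f$ be a $\mathbb P$-name for a function from $D$ to $I$. Let $\rho_i<\mu$ be an infinite cardinal for each $i\in I$. Then there are $p\in\mathbb P$ and $i\in I$ such that $\bigcap_{q\in W}B_i(q)$ is cofinal in $D$ for every nonempty set $W$ of at most $\rho_i$ extensions of $p$.*

The cardinals $\rho_i$ may be unbounded in $\mu$, and so may far exceed the closure of $\mathbb P$.

*Proof.* After reordering, we may assume that $I$ is an ordinal below $\rho$ and that $i\mapsto\rho_i$ is nondecreasing. Suppose the lemma fails. Then for each $p$ and $i$ we can choose a set $W(p,i)$ of at most $\rho_i$ extensions of $p$, and a point $x(p,i)\in D$, such that
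$$\text{for every }y\ge x(p,i),\text{ some }q\in W(p,i)\text{ forces }\dot f(y)\ne i. \tag{5}$$

Fix a lower bound for each decreasing sequence of length less than $\rho$, including the empty sequence. A *run* of length $j\le I$ is a decreasing sequence $\langle q_i:i<j\rangle$ with $q_i\in W(p_i,i)$, where $p_i$ is the fixed lower bound of $\langle q_k:k<i\rangle$.

For $j<I$ there are at most $\rho_j^{|j|}<\mu$ runs of length $j$. So at most $\mu$ pairs $(p_i,i)$ occur in all runs together. Choose $y\in D$ above all the corresponding points $x(p_i,i)$.

Using (5), recursively build a run of length $I$ in which $q_i$ forces $\dot f(y)\ne i$ for each $i$. A lower bound of this run forces $\dot f(y)\notin I$. This is a contradiction. ∎

*Proof of Proposition 9.* Fix a set $N$ of infinite cardinals that is cofinal in $\mu$ and has size $\operatorname{cf}(\mu)$. Let $I=N\times\mathcal R$. For $i=(\nu,R)\in I$, choose a regular $\rho_i\in(\nu,\mu)$ satisfying $(*)_{\rho_i}$, and define
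$$x\mathrel{E_i}y\iff x<y\text{ and }(x,\xi)<_R(y,\zeta)\text{ for some }\xi,\zeta<\nu.$$

*Step 1: narrowing the system.* Choose a regular $\rho\in(|I|,\mu)$ satisfying $(*)_\rho$. Apply it to the $\mu^+$-complete filter on $D$ generated by the sets $\{z:z>x\}$. This gives a generic ultrafilter $\mathcal U$. By (S2) and $\rho$-completeness, in the extension we can choose for each $x\in D$ a value $f(x)=(\nu,R)\in I$ such that
$$\{z:\exists\xi<\nu\ \ (x,\xi)<_R(z,0)\}\in\mathcal U.$$
Any two sets in $\mathcal U$ intersect. So by (S1), if $x<y$ and $f(x)=f(y)=i$, then $x\mathrel{E_i}y$.

Apply Lemma 10 to a name for $f$, obtaining $p$ and $i=(\nu,R)$. The ground-model set $B=B_i(p)$ is cofinal in $D$. For $x\in B$, choose $q_x\le p$ forcing $\dot f(x)=i$. If $y>x$ and $y\in B_i(q_x)$, then some condition forces $\dot f(x)=\dot f(y)=i$, and hence $x\mathrel{E_i}y$.

By the choice of $p$ and $i$, and the directedness of $D$, any $\rho_i$ of the sets
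$$\{y:x\mathrel{E_i}y\}\qquad(x\in B)$$
have a common element. So these sets all belong to one $\rho_i^+$-complete proper filter $F$ on $D$.

*Step 2: finding a branch.* Apply $(*)_{\rho_i}$ to $F$, obtaining a generic ultrafilter $\mathcal U'$. Since $\nu<\rho_i$, in this extension we can choose for each $x\in B$ a value $f'(x)=(\xi,\zeta)\in\nu\times\nu$ such that
$$\{z:(x,\xi)<_R(z,\zeta)\}\in\mathcal U'.$$
By (S1), if $x<y$ and $f'(x)=f'(y)=(\xi,\zeta)$, then $(x,\xi)<_R(y,\xi)$.

Apply Lemma 10 to the $\mu^+$-directed poset $B$ and a name for $f'$, with every bound equal to $\aleph_0$. We obtain a condition $p'$ and a value $(\xi,\zeta)$. Write $B'(q)$ for the associated subsets of $B$. The set $B'(p')$ is cofinal and lies in the ground model.

Let $x_0<x_1$ be in $B'(p')$. For $k<2$, choose $q_k\le p'$ forcing $\dot f'(x_k)=(\xi,\zeta)$. There is $y>x_1$ in $B'(q_0)\cap B'(q_1)$. Then $(x_k,\xi)<_R(y,\xi)$ for both $k$, so $(x_0,\xi)<_R(x_1,\xi)$ by (S1). Hence $\{(x,\xi):x\in B'(p')\}$ is a cofinal branch. ∎

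### 4.2. The model

The forcing is a standard iteration of Lévy collapses, as in [13] and [11, §2].

Assume there is a proper class of supercompact cardinals. By cutting off the universe if necessary, assume that no inaccessible cardinal is a limit of supercompact cardinals. Define a continuous increasing sequence $\langle\kappa_\alpha:\alpha\in\mathrm{Ord}\rangle$ as follows.

- $\kappa_0=\omega$.
- If $\alpha$ is zero or a successor, $\kappa_{\alpha+1}$ is the least supercompact cardinal above $\kappa_\alpha$.
- If $\alpha$ is a limit, $\kappa_{\alpha+1}=\kappa_\alpha^+$. In this case $\kappa_\alpha$ is singular.

Iterate with full support. Force with $\operatorname{Col}(\kappa_\alpha,{<}\kappa_{\alpha+1})$ at each nonlimit stage $\alpha$, and force trivially at limit stages. Let $G_\alpha$ be the generic for the first $\alpha$ stages.

For nonlimit $\alpha$, the first $\alpha$ stages have size less than $\kappa_{\alpha+1}$, and the rest of the iteration is $\kappa_\alpha$-directed closed. For limit $\alpha$, the cardinal $\kappa_\alpha^+$ stays regular. Otherwise it would acquire a cofinal sequence of length less than $\kappa_\alpha$, and that sequence would be added by an initial segment of size less than $\kappa_\alpha$.

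So the extension satisfies ZFC, and $\aleph_\alpha=\kappa_\alpha$ there for all $\alpha$. It also satisfies GCH. For nonlimit $\alpha$, stage $\alpha$ forces $2^{\kappa_\alpha}=\kappa_{\alpha+1}$. For limit $\alpha$, stage $\alpha+1$ does so.

**Lemma 11.** *In the extension, $(*)_\rho$ holds for every successor cardinal $\rho$.*

*Proof.* Let $\rho=\kappa_\alpha$ with $\alpha$ a successor. Put $\kappa=\kappa_{\alpha+1}$ and $W=V[G_\alpha]$. By the Lévy–Solovay theorem, $\kappa$ is supercompact in $W$.

Let $F$ be a $\kappa$-complete proper filter on $Z$ in the final model. Choose $\beta>\alpha$ so that $F$ and the final model's $\mathcal P(Z)$ belong to $V[G_\beta]$. Write $V[G_\beta]=W[g*h]$. Here $g$ is generic for $\mathbb C=\operatorname{Col}(\rho,{<}\kappa)$, and $h$ is generic for a $\kappa$-directed closed poset $\mathbb Q\in W[g]$.

In $W$, take a $\chi$-supercompactness embedding $j:W\to M$ with critical point $\kappa$, where $\chi$ is sufficiently large. We use the absorption theorem [3, Theorem 14.3]: if $\iota>\rho$ is inaccessible, then $\operatorname{Col}(\rho,{<}\iota)$ absorbs every $\rho$-closed forcing of size less than $\iota$, with quotient equivalent to $\operatorname{Col}(\rho,{<}\iota)$. Applied in $M[g]$, it gives a factorization
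$$j(\mathbb C)\simeq\mathbb C*\dot{\mathbb Q}*\dot{\mathbb R}$$
that is the identity on $\mathbb C$, with $\mathbb R$ a $\rho$-closed Lévy collapse.

Force with $\mathbb R$ over $W[g*h]$, obtaining $r$, and lift $j$ to
$$j:W[g]\to M'=M[g*h*r].$$
In $M'$, the set $j[h]$ is directed and has size less than $j(\kappa)$. So it has a lower bound in $j(\mathbb Q)$. Force with $j(\mathbb Q)$ below this bound. This forcing is $\rho$-closed, because $M'$ is closed under sequences of length less than $\rho$ in $W[g*h*r]$. The embedding now lifts to $j:W[g*h]\to M''$.

The set $j[F]$ belongs to $M''$ and has size less than $j(\kappa)$ there. Since $j(F)$ is $j(\kappa)$-complete, there is $z\in\bigcap j[F]$. Then
$$\{X\in\mathcal P(Z)^{W[g*h]}:z\in j(X)\}$$
is an ultrafilter extending $F$. It is $\rho$-complete, because $j$ has critical point above $\rho$ and no sequences of length less than $\rho$ were added.

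We have found in $V[G_\beta]$ a $\rho$-closed poset that adds the required ultrafilter. The rest of the iteration adds no subsets of $Z$ and no sequences of length less than $\rho$. So the same poset works in the final model. ∎

*Proof of Theorem B.* In the extension, GCH holds, so every singular cardinal is a strong limit. Lemma 11 and Proposition 9 now give the first assertion.

Given only infinitely many supercompact cardinals, use the first $\omega$ stages of the iteration. The same proof gives $(*)_{\aleph_n}$ for $0<n<\omega$, and $\aleph_\omega$ is a strong limit. So Proposition 9 applies to $\mu=\aleph_\omega$. ∎

**Remark.** The iteration of length $\omega$ is the one Magidor [13] used to make every stationary subset of $\aleph_{\omega+1}$ reflect. So stationary reflection and the tree property can hold together at $\aleph_{\omega+1}$. Fontanella and Magidor [4] had obtained this combination at $\aleph_{\omega^2+1}$.

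## References

1. U. Abraham and M. Magidor, Cardinal arithmetic, in *Handbook of Set Theory*, Springer, 2010.
2. W. Adkisson, Strong tree properties along many segments of successors of singulars, arXiv:2608.07689.
3. J. Cummings, Iterated forcing and elementary embeddings, in *Handbook of Set Theory*, Springer, 2010.
4. L. Fontanella and M. Magidor, Reflection of stationary sets and the tree property at the successor of a singular cardinal, *J. Symb. Log.* 82 (2017).
5. M. Foreman, Some problems in singular cardinals combinatorics, *Notre Dame J. Formal Logic* 46 (2005).
6. M. Gitik and A. Sharon, On SCH and the approachability property, *Proc. Amer. Math. Soc.* 136 (2008).
7. M. Golshani and Y. Hayut, The tree property on a countable segment of successors of singular cardinals, arXiv:1512.02792.
8. Y. Hayut and M. Magidor, Destructibility of the tree property at $\aleph_{\omega+1}$, arXiv:1603.05526.
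9. H. Jakob and A. Poveda, On Shelah's approachability ideal, arXiv:2508.04374.
10. R. B. Jensen, The fine structure of the constructible hierarchy, *Ann. Math. Logic* 4 (1972).
11. C. Lambie-Hanson, Robust reflection principles, arXiv:1510.04834.
12. M. Magidor, On the singular cardinals problem I, *Israel J. Math.* 28 (1977).
13. M. Magidor, Reflecting stationary sets, *J. Symb. Log.* 47 (1982).
14. M. Magidor and S. Shelah, The tree property at successors of singular cardinals, *Arch. Math. Logic* 35 (1996).
15. I. Neeman, Aronszajn trees and failure of the singular cardinal hypothesis, *J. Math. Log.* 9 (2009).
16. S. Shelah, *Cardinal Arithmetic*, Oxford University Press, 1994.
17. D. Sinapova, The tree property and the failure of the singular cardinal hypothesis at $\aleph_{\omega^2}$, *J. Symb. Log.* 77 (2012).
18. D. Sinapova and S. Unger, The tree property at $\aleph_{\omega^2+1}$ and $\aleph_{\omega^2+2}$, *J. Symb. Log.* 83 (2018).
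19. E. Specker, Sur un problème de Sikorski, *Colloq. Math.* 2 (1949).
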